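\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{On renormings with diameter 2 properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haller, Langemets, and P\~oldvere identified the three diameter $2$ properties of a Banach space with three kinds of octahedrality of the dual norm. We determine when these conditions can be achieved by renorming. A real Banach space has an equivalent norm with the local diameter $2$ property, the diameter $2$ property, or the strong diameter $2$ property exactly when it fails, respectively, the Radon--Nikod\'ym property, the convex point of continuity property, or strong regularity. Separability is not assumed. We also prove that the spaces with an equivalent locally octahedral norm are the non-Asplund spaces, and that every space containing $\ell_1$ can be renormed so that its bidual is octahedral.
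\end{abstract}

\maketitle

\section{Introduction}

Throughout, Banach spaces are real and nonzero. We write $B_X$, $S_X$, and $X^*$ for the closed unit ball, the unit sphere, and the dual of $X$, and $d(x,F)$ for the distance from a point to a set. A \emph{slice} of a bounded set is a nonempty intersection of that set with an open half-space. In a dual space, it is a \emph{weak$^*$ slice} if the half-space is weak$^*$ open.

Following \cite{ALN}, one says that $X$ has the
\begin{itemize}
\item \emph{local diameter $2$ property} if all slices of $B_X$ have diameter $2$;
\item \emph{diameter $2$ property} if all nonempty relatively weakly open subsets of $B_X$ have diameter $2$;
\item \emph{strong diameter $2$ property} if all convex combinations of slices of $B_X$ have diameter $2$.
\end{itemize}
The weak$^*$ versions for a dual space use weak$^*$ slices and weak$^*$ open sets. On the other side of the duality, the norm of $X$ is
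\begin{itemize}
\item \emph{locally octahedral} if, given $x\in S_X$ and $\eps>0$, some $y\in S_X$ satisfies $\|x\pm y\|\geq2-\eps$;
\item \emph{weakly octahedral} if, given a finite-dimensional subspace $F$, $f\in B_{X^*}$, and $\eps>0$, some $y\in S_X$ satisfies $\|x+y\|\geq(1-\eps)(|f(x)|+1)$ for all $x\in F$;
\item \emph{octahedral} if the same holds with $\|x\|$ in place of $|f(x)|$.
\end{itemize}
The two lists are connected by the main result of Haller, Langemets, and P\~oldvere (for the octahedral case see also \cite{G,BLR14}).

\begin{theorem}[{\cite[Theorems 3.1--3.6]{HLP}}]\label{thm:HLP}
A Banach space $X$ has the local diameter $2$ property, the diameter $2$ property, or the strong diameter $2$ property if and only if $X^*$ is, respectively, locally octahedral, weakly octahedral, or octahedral. Likewise, $X^*$ has one of the three weak$^*$ diameter $2$ properties if and only if $X$ has the corresponding kind of octahedrality.
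\end{theorem}

This theorem concerns a fixed norm, and it leaves open which spaces carry such norms. There are three obvious obstructions. Recall that $X$ has the \emph{Radon--Nikod\'ym property} (RNP), has the \emph{convex point of continuity property} (CPCP), or is \emph{strongly regular} if every nonempty closed bounded convex subset of $X$ has, respectively, slices, nonempty relatively weakly open subsets, or convex combinations of slices of arbitrarily small diameter. By Bourgain's lemma \cite[Lemma II.1]{GGMS}, a nonempty relatively weakly open subset of a bounded convex set contains a convex combination of slices of that set. Hence each of these three isomorphic properties implies the next.

Whether these are the only obstructions has been asked repeatedly: see \cite[p.~553]{BL} and \cite{ALN} for the RNP, and \cite{BLR15} and \cite[Question 2]{LL} for strong regularity. Schachermayer, Sersouri, and Werner \cite[Corollary 3.2]{SSW} renormed every space without the RNP so that all slices of the ball have diameter at least $1-\eps$, and Ivakhno \cite{I} obtained radius at least $1-\eps$. Diameter $1-\eps$ was reached for the other two properties in \cite{BLR17}. Better bounds were known for special classes: $2-\eps$ for slices in Banach lattices without the RNP \cite{W}, and $2$ for spaces containing $c_0$ (see \cite{ALN,BLR15}) and for duals of separable spaces containing $\ell_1$ \cite{LL}. The recent paper of L\'opez-P\'erez and Rueda Zoca \cite{LR} records the general bound $2-\eps$ for slices as open. It also poses the weaker problems of reaching radius $1$ for slices and for weakly open sets \cite[Questions 1 and 2]{LR}.

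We prove that there are no other obstructions, in any Banach space, and that the exact value $2$ can always be reached. The paper is arranged as follows.

Section~\ref{sec:wide} converts a lower bound for diameters into a form suitable for inductive constructions.

In Section~\ref{sec:d2p}, we show that a space can be renormed with the diameter $2$ property if and only if it fails the CPCP (Theorem~\ref{thm:d2p}), and with the strong diameter $2$ property if and only if it is not strongly regular (Theorem~\ref{thm:sd2p}).

In Section~\ref{sec:ld2p}, we show that a space can be renormed with the local diameter $2$ property if and only if it fails the RNP (Theorem~\ref{thm:ld2p}).

Section~\ref{sec:oct} treats dual norms. We characterize the spaces with a locally octahedral renorming, and the separable spaces with a weakly octahedral one. We also answer Godefroy's question \cite[p.~12]{G} on octahedral biduals, which was settled for separable spaces in \cite{LL}.

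\section{Wide sets}\label{sec:wide}

Part (a) of the first lemma is Mazur's argument from the construction of basic sequences.

\begin{lemma}\label{lem:mazur}
Let $Z$ and $\Gamma$ be Banach spaces with $\Gamma=Z^*$ or $Z=\Gamma^*$, and let $F$ be a finite-dimensional subspace of $Z$.
\begin{itemize}
\item[{\rm(a)}] For every $\gamma>0$, there is a convex $\sigma(Z,\Gamma)$-open neighbourhood $V$ of $0$ such that $\|z\|\leq3d(z,F)+\gamma$ for all $z\in V$.
\item[{\rm(b)}] Suppose that $A\subset MB_Z$ and that, for every finite-dimensional subspace $G$, some $z\in A$ satisfies $d(z,G)>1$. Then there are $z^+,z^-\in A$ and $g\in\Gamma$ with $\|g\|\leq M+2$, $g|_F=0$, and $g(z^\pm)=\pm1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a). Take a finite set $\Phi\subset B_\Gamma$ with $\|u\|\leq2\max_{f\in\Phi}|f(u)|$ for $u\in F$, and let $V=\{z\colon |f(z)|<\gamma/2\text{ for all }f\in\Phi\}$. If $z\in V$ and $u\in F$, then $\|u\|\leq\gamma+2\|z-u\|$, so $\|z\|\leq\gamma+3\|z-u\|$.

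(b). Finite-dimensional subspaces $G$ are $\sigma(Z,\Gamma)$-closed, so
\begin{equation}\label{eq:dist}
d(z,G)=\sup\{f(z)\colon f\in B_\Gamma,\ f|_G=0\}.
\end{equation}
Choose $z^\pm\in A$ with $d(z^+,F)>1$ and $d(z^-,F+\R z^+)>1$. By \eqref{eq:dist}, there are $f^\pm\in B_\Gamma$ vanishing on $F$ with $f^+(z^+)=f^-(z^-)=1$ and $f^-(z^+)=0$. Put $g=f^+-\bigl(1+f^+(z^-)\bigr)f^-$.
\end{proof}

\begin{definition}
Let $r\in\N$ and $\delta>0$. A nonempty bounded convex subset $K$ of a Banach space $X$ is \emph{$(r,\delta)$-wide} if, for all $p_1,\dots,p_r\in K$, every weak neighbourhood $V$ of $0$, and every finite-dimensional subspace $F$, there are $h\in B_{X^*}$ and $q_i\in K\cap(p_i+V)$ such that
\[
h|_F=0\qquad\text{and}\qquad h(q_i-p_i)\geq\delta\quad(i=1,\dots,r).
\]
\end{definition}

If $K$ is $(r,\delta)$-wide, then so is the symmetric set $K-K$: write $p_i=a_i-b_i$ and move only the points $a_i$.

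\begin{proposition}\label{prop:wide}
Let $K$ be a nonempty bounded convex subset of a Banach space $X$. If every convex combination of $r$ nonempty relatively weakly open subsets of $K$ has diameter greater than $16\delta$, then $K$ is $(r,\delta)$-wide.
\end{proposition}

\begin{proof}
We first prove an averaged version. Given $p_i$, $V$, $F$, and convex weights $\lambda_1,\dots,\lambda_r$, we claim that there are $h\in B_{X^*}$ and $q_i\in K\cap(p_i+V)$ with
\begin{equation}\label{eq:average}
h|_F=0\qquad\text{and}\qquad\sum_{i=1}^r\lambda_ih(q_i-p_i)>2\delta.
\end{equation}
We may shrink $V$ so that it is convex, open, and as in Lemma~\ref{lem:mazur}(a) with $\gamma=2\delta$. By the hypothesis, there are $q_i\in K\cap(p_i+V)$ such that $z=\sum_i\lambda_i(q_i-p_i)$ has norm greater than $8\delta$. Since $z\in V$, we get $d(z,F)>2\delta$, and \eqref{eq:dist} provides $h$.

To pass from the average to each individual $i$, we use Blackwell's approachability argument \cite{B}. Fix $p_i$, $F$, and a convex $V$. Let $D=\diam K>16\delta$ and $n\geq16rD^2/\delta^2$. Starting from $p_i^0=p_i$, apply the claim $n$ times to obtain $p_i^j\in K$ and $h_j\in B_{X^*}$, $j=1,\dots,n$, such that the increments $u_i^j=p_i^j-p_i^{j-1}$ satisfy
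\[
u_i^j\in\tfrac1nV,\qquad h_j|_F=0,\qquad h_j(u_i^l)=0\ \text{ and }\ |h_l(u_i^j)|<\frac{\delta}{2n}\quad\text{for }l<j.
\]
The weights are chosen as follows. Define $a^j,s^j\in\R^r$ by
\[
a_i^j=2\delta-h_j(u_i^j),\qquad s^0=0,\qquad s^j=s^{j-1}+a^j.
\]
At step $j$, use weights proportional to the positive part $(s^{j-1})^+$, or arbitrary weights if this vector is zero. Then \eqref{eq:average} gives $\langle(s^{j-1})^+,a^j\rangle\leq0$. As $|a_i^j|\leq2D$,
\[
\|(s^j)^+\|_2^2\leq\|(s^{j-1})^++a^j\|_2^2\leq\|(s^{j-1})^+\|_2^2+4rD^2.
\]
Thus $s_i^n\leq2D\sqrt{rn}\leq n\delta/2$, that is, $\frac1n\sum_jh_j(u_i^j)\geq3\delta/2$ for every $i$.

Put $h=\frac1n\sum_lh_l$ and $q_i=p_i^n$. Then $h|_F=0$, $q_i\in K\cap(p_i+V)$, and
\[
h(q_i-p_i)=\frac1n\sum_{l,j}h_l(u_i^j)\geq\frac{3\delta}2-\frac1n\cdot n^2\cdot\frac{\delta}{2n}=\delta.\qedhere
\]
\end{proof}

\section{Criteria for diameter 2 and strong diameter 2 renormings}\label{sec:d2p}

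Both theorems of this section come from one construction. Its increasing polytopes are modelled on the subset of $c_0$ from \cite{AOR}, which was used for renorming in \cite{BLR15}. The exact constant comes from a coding of the kind introduced by Maurey and Rosenthal \cite{MR}. We average $n$ functionals, each of which determines the block from which the next one is taken. Two different averages then meet in at most one block after their common initial part, so they interfere only by $O(1/n)$.

\begin{proposition}\label{prop:coding}
Let $\rho\in\N\cup\{\infty\}$ and $\delta>0$. Suppose that a Banach space $X$ contains a set $K$ which is $(r,\delta)$-wide for all positive integers $r\leq\rho$. Then $X$ has an equivalent norm whose unit ball $B$ has the following property. Whenever $r\leq\rho$ is a positive integer, $U_1,\dots,U_r$ are nonempty relatively weakly open subsets of $B$, and $\eps>0$, there are $g\in X^*$ and $y_i\in U_i$ with
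\[
\sup_Bg\leq1\qquad\text{and}\qquad g(y_i)>1-\eps\quad(i=1,\dots,r).
\]
In particular, if $2r\leq\rho$, then every convex combination of $r$ nonempty relatively weakly open subsets of $B$ has diameter $2$ in the new norm.
\end{proposition}

\begin{proof}
The last assertion follows by applying the first one to the $2r$ sets $\pm U_1,\dots,\pm U_r$. To prove the first, replace $K$ by a multiple of $K-K$. We may then assume that $K$ is symmetric and $\delta=2$. Fix $M$ with $K\subset MB_X$.

\medskip
\emph{Step 1: the blocks.} We construct symmetric polytopes $\{0\}=P_0\subset P_1\subset\dots\subset K$ and nonempty finite sets $H_k\subset B_{X^*}$, $k\geq1$, such that
\begin{itemize}
\item[(B1)] every $h\in H_k$ vanishes on $P_{k-1}$;
\item[(B2)] whenever $r\leq\min\{k,\rho\}$, $p_1,\dots,p_r\in P_{k-1}$, and $\varphi_1,\dots,\varphi_k\in B_{X^*}$, there are $h\in H_k$ and $q_1,\dots,q_r\in P_k$ such that, for all $i$, one has $h(q_i)\geq2$ and
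\[
|\varphi(q_i-p_i)|<2^{-k}\quad\text{for }\varphi\in\{\varphi_1,\dots,\varphi_k\}\cup H_1\cup\dots\cup H_{k-1}.
\]
\end{itemize}
Suppose that the construction has been carried out up to $k-1$, and fix $r\leq\min\{k,\rho\}$. For each point $(p_1,\dots,p_r,\varphi_1,\dots,\varphi_k)$ of the compact space $P_{k-1}^r\times(B_{X^*},w^*)^k$, wideness gives $h\in B_{X^*}$ vanishing on $P_{k-1}$ and $q_1,\dots,q_r\in K$ satisfying the inequalities in (B2). The same $h$ and $q_i$ work in a neighbourhood of that point, because $(p,\varphi)\mapsto\varphi(q_i-p)$ is continuous on $P_{k-1}\times(B_{X^*},w^*)$. So finitely many choices serve all points and all these $r$. Let $H_k$ consist of the chosen functionals, and let $P_k$ be the convex hull of $P_{k-1}$ and the chosen points $\pm q_i$.

\medskip
\emph{Step 2: the norm.} There are countably many tuples $(n;h_1,\dots,h_j)$ with $0\leq j<n$ and $h_1,\dots,h_j\in\bigcup_kH_k$. Enumerate them so that each comes after its initial segments. Choose an $\N$-valued map $\sigma$ that is strictly increasing along this enumeration and satisfies $\sigma(n;h_1,\dots,h_j)>n$. In particular, $\sigma$ is injective. Call $(h_1,\dots,h_n)$ \emph{special} if
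\[
h_j\in H_{\sigma(n;h_1,\dots,h_{j-1})}\qquad(j=1,\dots,n),
\]
and define seminorms
\[
\|x\|_n=\sup\Bigl\{\frac1n\sum_{j=1}^n|h_j(x)|\colon(h_1,\dots,h_n)\text{ is special}\Bigr\}\leq\|x\|.
\]
Put
\[
W=\Bigl\{x\in B_X+\bigcup_kP_k\colon\ \|x\|_n\leq1\text{ for all }n\Bigr\},\qquad B=\overline W.
\]
The set $W$ is convex and symmetric, and $B_X\subset W\subset(1+M)B_X$. Hence $B$ is the unit ball of an equivalent norm.

\medskip
\emph{Step 3: the points $y_i$.} Let $U_1,\dots,U_r$ and $\eps\in(0,1)$ be given. Since $\bigcup_{0<\theta<1}\theta W$ is an increasing union that is dense in $B$, there are $\theta\in(1-\eps/2,1)$ and $x_i\in U_i\cap\theta W$. For a sufficiently large $m\geq r$, we can write
\[
x_i=d_i+p_i^0,\qquad\|d_i\|\leq\theta,\qquad p_i^0\in P_m,
\]
and find $\varphi_1,\dots,\varphi_m\in B_{X^*}$ and $\alpha>0$ such that $U_i$ contains every $y\in B$ with $\max_l|\varphi_l(y-x_i)|<\alpha$. Choose $n\geq m$ so large that $\eta=2^{-n}$ satisfies
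\begin{equation}\label{eq:n}
\eta<\min\{\alpha,\eps/2\}\qquad\text{and}\qquad\theta+\eta+\frac{1+M}n\leq1.
\end{equation}

For $j=1,\dots,n$ in turn, put $k_j=\sigma(n;h_1,\dots,h_{j-1})$. Apply (B2) with $k=k_j$ to the points $p_i^{j-1}\in P_{k_j-1}$ and the functionals $\varphi_1,\dots,\varphi_m,0,\dots,0$. This gives $h_j\in H_{k_j}$ and $q_i^j\in P_{k_j}$. Set
\[
t_i^j=\frac{\theta-h_j(d_i)}{h_j(q_i^j)}\in[0,1],\qquad u_i^j=t_i^j(q_i^j-p_i^{j-1}),\qquad p_i^j=p_i^{j-1}+u_i^j\in P_{k_j}.
\]
By (B1), $h_j(d_i+p_i^j)=\theta$. Note that $n<k_1<\dots<k_n$, so $\sum_j2^{-k_j}<\eta$. Define
\[
y_i=d_i+p_i^n=x_i+\sum_{j=1}^nu_i^j.
\]

\medskip
\emph{Step 4: the estimates.} Let $h\in H_k$. Then $h(u_i^j)=0$ if $k_j<k$, by (B1), and $|h(u_i^j)|<2^{-k_j}$ if $k_j>k$, by (B2). Consequently,
\begin{align}
|h_j(y_i)-\theta|&\leq\eta\qquad(j=1,\dots,n),\label{eq:own}\\
|h(y_i-x_i)|&\leq\eta\qquad\bigl(h\in H_k,\ k\notin\{k_1,\dots,k_n\}\bigr).\label{eq:other}
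\end{align}

We check that $y_i\in W$. By the injectivity of $\sigma$, a special sequence of length $n'\neq n$ uses none of the block indices $k_j$. So \eqref{eq:other} gives
\[
\|y_i\|_{n'}\leq\|x_i\|_{n'}+\eta\leq\theta+\eta\leq1.
\]
Now let $(h_1',\dots,h_n')$ be special, and let $j_0$ be the first index with $h_{j_0}'\neq h_{j_0}$ (put $j_0=n+1$ if there is none). For $j<j_0$, we have $|h_j'(y_i)|\leq\theta+\eta$ by \eqref{eq:own}. For $j>j_0$, the index $\sigma(n;h_1',\dots,h_{j-1}')$ exceeds $m$ and is none of $k_1,\dots,k_n$. Hence $h_j'(x_i)=h_j'(d_i)$, and \eqref{eq:other} again gives $|h_j'(y_i)|\leq\theta+\eta$. The one remaining term is at most $\|y_i\|\leq1+M$. By \eqref{eq:n}, $\|y_i\|_n\leq1$. Thus $y_i\in W$.

Finally, $|\varphi_l(y_i-x_i)|<\eta<\alpha$ by (B2), so $y_i\in U_i$. The sequence $(h_1,\dots,h_n)$ is special, so $g=\frac1n\sum_jh_j$ is at most $1$ on $B$. By \eqref{eq:own}, $g(y_i)\geq\theta-\eta>1-\eps$.
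\end{proof}

\begin{theorem}\label{thm:d2p}
For a Banach space $X$, the following conditions are equivalent:
\begin{itemize}
\item[{\rm(i)}] $X$ fails the CPCP;
\item[{\rm(ii)}] $X$ has an equivalent norm with the diameter $2$ property;
\item[{\rm(ii')}] for every $m\in\N$, $X$ has an equivalent norm in which every convex combination of $m$ nonempty relatively weakly open subsets of the unit ball has diameter $2$;
\item[{\rm(iii)}] $X$ has an equivalent norm whose dual norm is weakly octahedral.
\end{itemize}
\end{theorem}

\begin{proof}
(ii')$\Rightarrow$(ii)$\Rightarrow$(i) holds by definition, and (ii)$\Leftrightarrow$(iii) by Theorem~\ref{thm:HLP}.

\medskip
(i)$\Rightarrow$(ii'). There are $c>0$ and a nonempty bounded convex set $K$ whose nonempty relatively weakly open subsets all have diameter greater than $c$. In a convex combination of $r\leq2m$ such subsets, some weight is at least $1/(2m)$, so the combination has diameter greater than $c/(2m)$. By Proposition~\ref{prop:wide}, $K$ is $(r,c/(32m))$-wide for all $r\leq2m$. Apply Proposition~\ref{prop:coding} with $\rho=2m$.
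\end{proof}

\begin{theorem}\label{thm:sd2p}
For a Banach space $X$, the following conditions are equivalent:
\begin{itemize}
\item[{\rm(i)}] $X$ is not strongly regular;
\item[{\rm(ii)}] $X$ has an equivalent norm with the strong diameter $2$ property;
\item[{\rm(iii)}] $X$ has an equivalent norm whose dual norm is octahedral.
\end{itemize}
\end{theorem}

\begin{proof}
(ii)$\Rightarrow$(i) holds by definition, and (ii)$\Leftrightarrow$(iii) by Theorem~\ref{thm:HLP}.

\medskip
(i)$\Rightarrow$(ii). There are $c>0$ and a nonempty bounded convex set $K$ whose convex combinations of slices all have diameter greater than $c$. By Bourgain's lemma, the same holds for convex combinations of nonempty relatively weakly open subsets. By Proposition~\ref{prop:wide}, $K$ is $(r,c/16)$-wide for every $r$. Apply Proposition~\ref{prop:coding} with $\rho=\infty$.
\end{proof}

Ghoussoub, Maurey, and Schachermayer \cite[Theorem VI.1]{GMS} constructed a strongly regular space that fails the CPCP. Renorming it by Theorem~\ref{thm:d2p} answers \cite[Question 3]{LR}. The results of \cite{LR} come within an arbitrary $\eps>0$ of the next statement.

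\begin{corollary}
There is a strongly regular Banach space with the diameter $2$ property.
\end{corollary}

\section{A criterion for local diameter 2 renormings}\label{sec:ld2p}

\begin{theorem}\label{thm:ld2p}
For a Banach space $X$, the following conditions are equivalent:
\begin{itemize}
\item[{\rm(i)}] $X$ fails the RNP;
\item[{\rm(ii)}] $X$ has an equivalent norm with the local diameter $2$ property;
\item[{\rm(iii)}] $X$ has an equivalent norm whose dual norm is locally octahedral.
\end{itemize}
\end{theorem}

Again only (i)$\Rightarrow$(ii) needs proof. If $X$ fails the CPCP, it follows from Theorem~\ref{thm:d2p}. Until the end of the proof, we therefore assume that \emph{$X$ has the CPCP and fails the RNP}. We shall build a bush together with functionals that detect its nodes. Building bushes from extreme points in the bidual and small combinations of slices is an idea from Schachermayer's work on the Krein--Milman property \cite{S}.

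After scaling, there is a nonempty closed convex set $K\subset MB_X$ all of whose slices have diameter greater than $10$. Let $\widetilde K$ be its weak$^*$ closure in $X^{**}$, let $E$ be the set of extreme points of $\widetilde K$, and put $L=M+2$. In this section, \emph{open} means weak$^*$ open in $X^{**}$, and elements of $X^*$ are regarded as functions on $X^{**}$. We use Choquet's lemma: if $U$ is open and $e\in E\cap U$, then there are $\varphi\in X^*$ and $c\in\R$ with
\begin{equation}\label{eq:choquet}
e\in\{z\in\widetilde K\colon\varphi(z)>c\}\subset U.
\end{equation}

\begin{lemma}\label{lem:split}
Let $U$ be an open convex set that meets $E$, and let $\eta>0$. There are finitely many open convex sets $V_i\subset U$, each meeting $E$, and convex weights $\lambda_i$ such that $\diam\sum_i\lambda_i(V_i\cap K)\leq\eta$.
\end{lemma}

\begin{proof}
Take $\varphi$ and $c$ as in \eqref{eq:choquet}. Put $s=\sup_K\varphi>c$, $b=(s+c)/2$, and $C=\{x\in K\colon\varphi(x)\geq b\}$. By the CPCP, there is an open set $O$ such that $O\cap C$ is nonempty and has diameter at most $\eta/2$. The points with $\varphi(x)>b$ are norm dense in $C$, so we may assume that $O\subset\{\varphi>b\}$. Then $O\cap K=O\cap C$.

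By the Krein--Milman theorem, $O$ contains a convex combination $\sum_i\mu_ie_i$ of points of $E$. Choose an open convex neighbourhood $V$ of $0$ with $\sum_i\mu_ie_i+V\subset O$. The sets $(e_i+V)\cap K$ are nonempty, and
\[
\sum_i\mu_i\bigl((e_i+V)\cap K\bigr)\subset O\cap K.
\]
Let $I=\{i\colon\varphi(e_i)>c\}$ and $\mu=\sum_{i\in I}\mu_i$. From $b<\mu s+(1-\mu)c$ we get $\mu>1/2$. For $i\in I$, we have $e_i\in U$; put $V_i=U\cap(e_i+V)$ and $\lambda_i=\mu_i/\mu$. A translate of $\mu\sum_{i\in I}\lambda_i(V_i\cap K)$ lies in $O\cap K$, which gives the estimate.
\end{proof}

\begin{lemma}\label{lem:far}
Let $U$ be an open set that meets $E$, and let $F$ be a finite-dimensional subspace of $X^{**}$. There is $g\in X^*$ with $\|g\|\leq L$ that vanishes on $F$ and takes both values $1$ and $-1$ on $E\cap U$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mazur}(b), it suffices to rule out the existence of a finite-dimensional subspace $G$ with $d(z,G)\leq1$ for all $z\in E\cap U$. Suppose that $G$ exists, and fix $e\in E\cap U$. Apply Lemma~\ref{lem:mazur}(a) to $G+\R e$ with $\gamma=1$. It lets us shrink $U$ around $e$ so that $\|z-e\|\leq4$ for all $z\in E\cap U$.

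Take $\varphi$ and $c$ as in \eqref{eq:choquet}, and put $s=\sup_K\varphi$. The weak$^*$ compact convex sets
\[
D=\{z\in\widetilde K\colon\|z-e\|\leq4\},\qquad D'=\{z\in\widetilde K\colon\varphi(z)\leq c\}
\]
cover $E$, so $\widetilde K=\conv(D\cup D')$. If $x\in K$ and $\varphi(x)>s-\alpha$, then the weight of $D'$ in a representation of $x$ is less than $\alpha/(s-c)$. Hence $\|x-e\|\leq4+2M\alpha/(s-c)$. For small $\alpha$, we obtain a slice of $K$ of diameter at most $10$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ld2p}]
Put $\beta=1/(2L)$ and $\eta_j=2^{-j-3}\beta$ for $j\geq0$.

\medskip
\emph{Step 1: the tree.} We construct a countable rooted tree. Write $|t|$ for the level of a node $t$, the root $o$ having level $0$. Each node $t$ is created together with an open convex set $U_t$ that meets $E$. As soon as it is created, we apply Lemma~\ref{lem:split} to $U_t$ and $\eta_{|t|}$, obtaining finitely many sets $V_{t,i}\subset U_t$ and weights $\lambda_{t,i}$, and we choose
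\[
e_{t,i}\in E\cap V_{t,i},\qquad x_t\in\sum_i\lambda_{t,i}(V_{t,i}\cap K)\subset U_t\cap K.
\]

At stage $0$, create the root with $U_o=X^{**}$. At stage $k\geq1$, select a pair $(t,i)$ with $t$ already created, and put
\[
O_k=\{z\in V_{t,i}\colon|g_l(z-e_{t,i})|<2^{-k-1}\text{ for }1\leq l<k\}.
\]
By Lemma~\ref{lem:far}, there is $g_k\in LB_{X^*}$ that takes the values $1$ and $-1$ on $E\cap O_k$ and vanishes at all the points $x_s$ and $e_{s,j}$ chosen so far. Create two children $k^+$ and $k^-$ of $t$, with
\[
U_{k^\pm}=\{z\in O_k\colon|g_k(z)\mp1|<2^{-k-1}\}.
\]
Their level $\ell(k)$ is at most $k$. We arrange the selections so that, for every pair $(t,i)$, the set $N_{t,i}$ of stages at which it is selected is infinite.

Let $\chi_l(s)=\pm1$ if $s$ is $l^\pm$ or one of its descendants, and let $\chi_l(s)=0$ otherwise. We claim that, if $s$ is created at stage $k$ and $z$ is $x_s$ or one of the points $e_{s,j}$, then
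\[
|g_l(z)-\chi_l(s)|\leq\sum_{l\leq n\leq k}2^{-n-1}.
\]
For $k<l$, both sides vanish. For $k=l$, this is the definition of $U_s$. For $k>l$, let $(t,i)$ be the pair selected at stage $k$. Then $\chi_l(s)=\chi_l(t)$ and $z\in O_k$, so the claim follows by induction from the claim for $e_{t,i}$.

\medskip
\emph{Step 2: the functionals.} Let $g_{t,i}$ be a weak$^*$ cluster point of $(g_k)_{k\in N_{t,i}}$, and put $h_k=g_k-g_{t,i}$ for $k\in N_{t,i}$. Each $g_{t,i}$ vanishes at every $x_s$, since $g_k(x_s)=0$ for all large $k$. Thus $\|h_k\|\leq2L$, and
\begin{align}
&|h_k(x_s)-\chi_k(s)|\leq2^{-k}&&\text{for all $k$ and $s$},\label{eq:detect}\\
&\inf_{k\in N_{t,i}}|h_k(d)|=0&&\text{for all $d\in X$ and all $(t,i)$}.\label{eq:cluster}
\end{align}

Call a pair $(d,s)$ \emph{admissible} if $d\in\beta B_X$, $s$ is a node, and $|h_k(d)|\leq2^{-\ell(k)}$ whenever $\chi_k(s)\neq0$. The pair $(d,o)$ is admissible for every $d\in\beta B_X$. For an admissible pair and any $k$,
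\begin{equation}\label{eq:bound}
|h_k(d+x_s)|\leq1+2^{1-\ell(k)}.
\end{equation}
This follows from \eqref{eq:detect}, using $|h_k(d)|\leq1$ when $\chi_k(s)=0$.

If $(d,t)$ is admissible, then \eqref{eq:cluster} gives, for each $i$, a stage $k_i\in N_{t,i}$ such that both $(d,k_i^+)$ and $(d,k_i^-)$ are admissible. Since $x_{k_i^\pm}\in V_{t,i}\cap K$,
\begin{equation}\label{eq:bush}
\Bigl\|x_t-\sum_i\lambda_{t,i}x_{s_i}\Bigr\|\leq\eta_{|t|}\quad\text{for every choice of }s_i\in\{k_i^+,k_i^-\}.
\end{equation}

\medskip
\emph{Step 3: the norm.} We remove the errors in \eqref{eq:bush} by passing to a limit, in the spirit of \cite{KR}. Let $A_j$ be the closed convex hull of the points $\pm(d+x_s)$ with $(d,s)$ admissible and $|s|\geq j$, and put $B=\bigcap_{j\geq0}A_j$. By \eqref{eq:bush} and convexity, $d(a,A_{j+1})\leq\eta_j$ for all $a\in A_j$. Moving successively from $A_l$ to $A_{l+1}$ by at most $2\eta_l$ produces a Cauchy sequence whose limit is in $B$. Hence
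\begin{equation}\label{eq:near}
A_j\subset B+2^{-j-1}\beta B_X.
\end{equation}
Since $A_0$ contains $\pm x_o+\beta B_X$, it contains $\beta B_X$. By \eqref{eq:near}, $\sup_B\varphi\geq\beta\|\varphi\|/2$ for all $\varphi\in X^*$. Therefore the closed bounded symmetric convex set $B$ contains $\frac\beta2B_X$, and it is the unit ball of an equivalent norm $|\cdot|$.

\medskip
\emph{Step 4: the slices.} Let $S=\{y\in B\colon\varphi(y)>1-\alpha\}$, where $\sup_B\varphi=1$ and $\alpha>0$. Let $j$ be so large that $2^{-j}\beta\|\varphi\|<\alpha/2$. As $B\subset A_j$, there is an admissible pair $(d,t)$ with $|t|\geq j$ and $|\varphi(d+x_t)|>1-\alpha/2$. The sets $S$ and $-S$ have the same diameter, so we may assume that $\varphi(d+x_t)>1-\alpha/2$.

In \eqref{eq:bush}, choose each $s_i$ to give the smaller of the two values of $\varphi(x_{s_i})$. It follows that some $k=k_i$ satisfies
\[
\varphi(d+x_{k^\pm})>1-\frac\alpha2-\eta_j\|\varphi\|\qquad\text{for both signs}.
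\]
By \eqref{eq:near}, there are $y^\pm\in B$ within distance $2^{-j-1}\beta$ of $d+x_{k^\pm}$, and both lie in $S$. Since $k\geq\ell(k)>j$, \eqref{eq:detect} gives
\[
h_k(y^+-y^-)\geq2-2^{1-k}-2L\cdot2^{-j}\beta\geq2-2^{1-j},
\]
while $\sup_Bh_k\leq1+2^{-j}$ by \eqref{eq:bound}. So the $|\cdot|$-diameter of $S$ is at least $(2-2^{1-j})/(1+2^{-j})$ for all large $j$, and it equals $2$.
\end{proof}

The predual of the James tree space fails the RNP and has the point of continuity property, which implies the CPCP (see \cite{EW}). This gives a positive answer to the question in \cite[Remark 3.4]{RZ}.

\begin{corollary}
There is a Banach space with both the point of continuity property and the local diameter $2$ property.
\end{corollary}

\section{Octahedral renormings}\label{sec:oct}

Godefroy \cite[Theorem II.4]{G} proved that a Banach space has an equivalent octahedral norm if and only if it contains an isomorphic copy of $\ell_1$. We give the analogues for the two weaker kinds of octahedrality, and then a strengthening for the bidual. Twice we use the standard fact that an equivalent norm on a closed subspace extends to an equivalent norm on the whole space.

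Recall from \cite[Section I.5]{DGZ} that $X$ is an Asplund space if and only if every separable subspace of $X$ has a separable dual. This holds if and only if every nonempty bounded subset of $X^*$ has weak$^*$ slices (equivalently, nonempty relatively weak$^*$ open subsets) of arbitrarily small diameter. The first half of the next proof is a variant of Stegall's construction \cite{St}.

\begin{theorem}\label{thm:loh}
A Banach space $X$ has an equivalent locally octahedral norm if and only if it is not an Asplund space.
\end{theorem}

\begin{proof}
Necessity follows from Theorem~\ref{thm:HLP}. For sufficiency, we need a dual unit ball whose weak$^*$ slices all have diameter $2$.

\medskip
\emph{The separable case.} There is a nonempty bounded set $A\subset X^*$ whose nonempty relatively weak$^*$ open subsets have diameter greater than $8$. Translating $A$ and adding $B_{X^*}$ preserves this, so we may assume that $B_{X^*}\subset A\subset MB_{X^*}$. Put $L=M+2$.

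Every nonempty relatively weak$^*$ open $U\subset A$ satisfies the hypothesis of Lemma~\ref{lem:mazur}(b). Otherwise, Lemma~\ref{lem:mazur}(a) would give a relative neighbourhood of a point $e\in U$ lying within distance $4$ of $e$, as in Lemma~\ref{lem:far}.

Let $(x_k)$ be dense in $B_X$, and let $(d_k)$ be weak$^*$ dense in $L^{-1}B_{X^*}$. Start with $W_0=\{0\}$. At stage $k$, select $w\in W_{k-1}$. Choose $w_k^\pm\in A$ and $g_k\in LB_X$ such that $g_k$ is annihilated by $W_{k-1}$, $w_k^\pm(g_k)=\pm1$, and
\[
|(w_k^\pm-w)(x)|<2^{-k}\quad\text{for }x\in\{x_1,\dots,x_k,g_1,\dots,g_{k-1}\}.
\]
Put $W_k=W_{k-1}\cup\{w_k^+,w_k^-,d_k\}$. Arrange that every point of $W=\bigcup_kW_k$ is selected infinitely often. By induction, $|w(g_l)|\leq1+\sum_{l<n\leq k}2^{-n}$ for $w\in W_k$. Hence $|w(g_l)|\leq1+2^{-l}$ for all $w\in W$.

The weak$^*$ closed convex hull $B$ of $W\cup-W$ contains $L^{-1}B_{X^*}$, so it is the unit ball of an equivalent dual norm. If $S$ is a weak$^*$ slice of $B$, then $S$ or $-S$ contains some $w\in W$. That slice contains $w_k^\pm$ for all large $k$ at which $w$ is selected. The new distance between these two points is at least $2/(1+2^{-k})$.

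\medskip
\emph{The general case.} Let $Y\subset X$ be a closed separable subspace that is not Asplund. Renorm $X$ so that $Y$ is locally octahedral, and let $R\colon X^*\to Y^*$ be the restriction map. By Zorn's lemma, there is a minimal weak$^*$ compact convex set $C\subset B_{X^*}$ with $R(C)=B_{Y^*}$. If $S$ is a weak$^*$ slice of $C$, then $R(C\setminus S)$ is a proper weak$^*$ compact convex subset of $B_{Y^*}$. So $R(S)$ contains a weak$^*$ slice of $B_{Y^*}$ and has diameter $2$.

Put $B=\conv(C\cup-C)+B_{Y^\perp}$. Since $B_{X^*}\subset C+2B_{Y^\perp}\subset2B$, the set $B$ is the unit ball of an equivalent dual norm, and $R(B)=B_{Y^*}$. Every weak$^*$ slice of $B$ contains a translate of $S$ or $-S$ for some weak$^*$ slice $S$ of $C$. It therefore has diameter $2$ in the new norm.
\end{proof}

\begin{theorem}\label{thm:woh}
A separable Banach space $X$ has an equivalent weakly octahedral norm if and only if there are $c>0$ and a nonempty weak$^*$ compact convex set $K\subset X^*$ whose nonempty relatively weak$^*$ open subsets all have diameter greater than $c$.
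\end{theorem}

\begin{proof}
Necessity follows from Theorem~\ref{thm:HLP}. For sufficiency, repeat the proof of Theorem~\ref{thm:d2p} with $m=1$ in the space $X^*$, using the weak$^*$ topology and taking all functionals from $X$. Proposition~\ref{prop:wide} is unchanged, because Lemma~\ref{lem:mazur} and \eqref{eq:dist} cover this duality.

Proposition~\ref{prop:coding} needs two changes. First, require (B2) only when $\varphi_1,\dots,\varphi_k$ are the first $k$ terms of a fixed dense sequence in $B_X$, so that only the compactness of $P_{k-1}^r$ is used. Second, let $B$ be the weak$^*$ closure of $W$, so that it is a dual ball. The fixed sequence determines the weak$^*$ topology of $B$, and $\bigcup_{0<\theta<1}\theta W$ is weak$^*$ dense in $B$. Steps 3 and 4 therefore apply as written, with further terms of the sequence in place of the zero functionals. Thus $X^*$ gets the weak$^*$ diameter $2$ property, and Theorem~\ref{thm:HLP} finishes the proof.
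\end{proof}

\begin{remark}
We do not know whether separability can be dropped from Theorem~\ref{thm:woh}.
\end{remark}

Langemets and L\'opez-P\'erez \cite{LL} proved the last theorem for separable spaces, using Talagrand's subset of $C(\Delta)^*$ from \cite[Theorem 4.6]{SSW}. We follow their method, and the smoothing operator below is Talagrand's. The additional observation is that this operator also acts on the injective space $L_\infty(\Delta)$.

\begin{theorem}\label{thm:bidual}
A Banach space $X$ has an equivalent norm whose bidual norm is octahedral if and only if it contains an isomorphic copy of $\ell_1$.
\end{theorem}

\begin{proof}
If $X^{**}$ is octahedral, then so is $X$ by Theorem~\ref{thm:HLP}, and Godefroy's theorem gives a copy of $\ell_1$.

Conversely, renorm $X$ so that it contains an isometric copy $(y_k)$ of the unit vector basis of $\ell_1$, with closed span $Y$. Equip the group $\Delta=\{-1,1\}^\N$ with Haar measure, and let $r_k$ be its coordinate functions. Since $L_\infty=L_\infty(\Delta)$ is $1$-injective, there is a norm-one operator $T\colon X\to L_\infty$ with $Ty_k=r_k$.

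Partition $\N$ into sets $J_n$ of cardinality $n^4$, $n\geq2$, and put $\theta_k=1-1/n$ for $k\in J_n$. Let $\nu$ be the product probability measure on $\Delta$ with $\int r_k\,d\nu=\theta_k$. Define $Q\colon L_\infty\to L_\infty$ by $Qf=f*\nu$. Then $Qr_k=\theta_kr_k$, so $\|QTy\|\geq\|y\|/2$ on $Y$. Consequently,
\[
|x|=\|QTx\|+d(x,Y)
\]
is an equivalent norm, with dual ball $B=T^*Q^*(B_{L_\infty^*})+B_{Y^\perp}$. By Theorem~\ref{thm:HLP}, it suffices to show that convex combinations of slices of $B$ have diameter $2$.

Let $\tau_k$ be the translation that changes the sign of the $k$th coordinate. For $k\in J_n$, the densities
\[
\frac{d(\nu-\tau_k\nu)}{d\nu}=\frac{2\theta_kr_k}{1+\theta_kr_k}
\]
are bounded by $2n$, and they are independent with mean zero under $\nu$. Estimating the $L_1(\nu)$-norm by the $L_2(\nu)$-norm, we get, for all signs $\epsilon_k$,
\begin{equation}\label{eq:influence}
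\Bigl\|\sum_{k\in J_n}\epsilon_k(Q-\tau_kQ)\Bigr\|\leq\Bigl\|\sum_{k\in J_n}\epsilon_k(\nu-\tau_k\nu)\Bigr\|\leq2n^3.
\end{equation}

Let $S_i=\{z\in B\colon\varphi_i(z)>c_i\}$, $i=1,\dots,m$, be slices, where $\varphi_i\in X^{**}$. The ball of $L_\infty^*$ is the convex hull of the positive norm-one functionals and their negatives. So, after replacing some $S_i$ by $-S_i$, which does not change the diameters of convex combinations, there are $\alpha>0$, positive norm-one $\mu_i\in L_\infty^*$, and $v_i\in B_{Y^\perp}$ such that
\[
z_i=T^*Q^*\mu_i+v_i\quad\text{satisfies}\quad\varphi_i(z_i)>c_i+\alpha.
\]
Take $n$ with $2\sum_i\|\varphi_i\|<n\alpha$. Each $\mu_i$ is a convex combination of its normalized restrictions to the atoms of the algebra generated by $r_k$, $k\in J_n$. Passing to one of these restrictions, we may assume that $\mu_i(r_k)\in\{-1,1\}$ for all $k\in J_n$.

Put $z_i^k=T^*Q^*(\mu_i\circ\tau_k)+v_i\in B$. By \eqref{eq:influence},
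\[
\sum_{k\in J_n}\sum_{i=1}^m|\varphi_i(z_i-z_i^k)|\leq2n^3\sum_{i=1}^m\|\varphi_i\|<n^4\alpha.
\]
Hence there is $k\in J_n$ with $z_i^k\in S_i$ for all $i$. The numbers $z_i(y_k)$ and $z_i^k(y_k)$ are $\theta_k$ and $-\theta_k$ in some order, and $|y_k|=\theta_k$. Thus the norm-one vector $y_k/\theta_k$ takes both values $1$ and $-1$ on every $S_i$. Every convex combination of $S_1,\dots,S_m$ therefore has diameter $2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALN}
T.~A. Abrahamsen, V.~Lima, and O.~Nygaard, \emph{Remarks on diameter 2 properties}, J. Convex Anal. \textbf{20} (2013), 439--452.

\bibitem{AOR}
S.~Argyros, E.~Odell, and H.~Rosenthal, \emph{On certain convex subsets of $c_0$}, Lecture Notes in Math., vol.~1332, Springer, Berlin, 1988, 80--111.

\bibitem{BL}
J.~Becerra Guerrero and G.~L\'opez-P\'erez, \emph{Relatively weakly open subsets of the unit ball in functions spaces}, J. Math. Anal. Appl. \textbf{315} (2006), 544--554.

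\bibitem{BLR14}
J.~Becerra Guerrero, G.~L\'opez-P\'erez, and A.~Rueda Zoca, \emph{Octahedral norms and convex combination of slices in Banach spaces}, J. Funct. Anal. \textbf{266} (2014); arXiv:1309.3866.

\bibitem{BLR15}
J.~Becerra Guerrero, G.~L\'opez-P\'erez, and A.~Rueda Zoca, \emph{Extreme differences between weakly open subsets and convex combinations of slices in Banach spaces}, Adv. Math. \textbf{269} (2015), 56--70.

\bibitem{BLR17}
J.~Becerra Guerrero, G.~L\'opez-P\'erez, and A.~Rueda Zoca, \emph{Lipschitz slices versus linear slices in Banach spaces}, arXiv:1604.04430.

\bibitem{B}
D.~Blackwell, \emph{An analog of the minimax theorem for vector payoffs}, Pacific J. Math. \textbf{6} (1956), 1--8.

\bibitem{DGZ}
R.~Deville, G.~Godefroy, and V.~Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman Scientific \& Technical, Harlow, 1993.

\bibitem{EW}
G.~A. Edgar and R.~F. Wheeler, \emph{Topological properties of Banach spaces}, Pacific J. Math. \textbf{115} (1984), 317--350.

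\bibitem{GGMS}
N.~Ghoussoub, G.~Godefroy, B.~Maurey, and W.~Schachermayer, \emph{Some topological and geometrical structures in Banach spaces}, Mem. Amer. Math. Soc. \textbf{70} (1987), no.~378.

\bibitem{GMS}
N.~Ghoussoub, B.~Maurey, and W.~Schachermayer, \emph{Geometrical implications of certain infinite-dimensional decompositions}, Trans. Amer. Math. Soc. \textbf{317} (1990), 541--584.

\bibitem{G}
G.~Godefroy, \emph{Metric characterization of first Baire class linear forms and octahedral norms}, Studia Math. \textbf{95} (1989), 1--15.

\bibitem{HLP}
R.~Haller, J.~Langemets, and M.~P\~oldvere, \emph{On duality of diameter 2 properties}, J. Convex Anal. \textbf{22} (2015), 465--483.

\bibitem{I}
Y.~Ivakhno, \emph{On sets with extremely big slices}, Zh. Mat. Fiz. Anal. Geom. \textbf{2} (2006), 94--103.

\bibitem{KR}
K.~Kunen and H.~Rosenthal, \emph{Martingale proofs of some geometrical results in Banach space theory}, Pacific J. Math. \textbf{100} (1982), 153--175.

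\bibitem{LL}
J.~Langemets and G.~L\'opez-P\'erez, \emph{Bidual octahedral renormings and strong regularity in Banach spaces}, J. Inst. Math. Jussieu \textbf{20} (2021), 569--585.

\bibitem{LR}
G.~L\'opez-P\'erez and A.~Rueda Zoca, \emph{Strongly regular Banach spaces with big weakly open subsets in the unit ball}, arXiv:2607.12471.

\bibitem{MR}
B.~Maurey and H.~P. Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. \textbf{61} (1977), 77--98.

\bibitem{RZ}
A.~Rueda Zoca, \emph{Diameter, radius and Daugavet index of thickness of slices in Banach spaces}, arXiv:2306.01467.

\bibitem{S}
W.~Schachermayer, \emph{The Radon--Nikod\'ym property and the Krein--Milman property are equivalent for strongly regular sets}, Trans. Amer. Math. Soc. \textbf{303} (1987), 673--687.

\bibitem{SSW}
W.~Schachermayer, A.~Sersouri, and E.~Werner, \emph{Moduli of non-dentability and the Radon--Nikod\'ym property}, Israel J. Math. \textbf{65} (1989), 225--256.

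\bibitem{St}
C.~Stegall, \emph{The Radon--Nikodym property in conjugate Banach spaces}, Trans. Amer. Math. Soc. \textbf{206} (1975), 213--223.

\bibitem{W}
E.~Werner, \emph{Nondentable solid subsets in Banach lattices failing RNP. Applications to renormings}, Proc. Amer. Math. Soc. \textbf{107} (1989), 611--620.

\end{thebibliography}
\end{document}
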